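# First-order formulae for the dimension and escape rate of non-conformal open systems, with applications to Diophantine approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study volume-preserving partially hyperbolic diffeomorphisms whose unstable leaves equidistribute exponentially fast, opened by small random holes with arbitrary ergodic driving. We prove that the quenched escape rate is $\Theta\epsilon^d+o(\epsilon^d)$, where $\Theta$ is a weighted average of local extremal indices. Our main result is that, for typical hole centres, the surviving set has Hausdorff dimension $d-\Theta\epsilon^d/\lambda+o(\epsilon^d)$, where $\lambda$ is the largest Lyapunov exponent. We assume no conformality, bunching or domination inside the unstable bundle, and no genericity of the map. The same method gives the first-order term of the dimension of the set of badly approximable matrices with arbitrary weights. This extends theorems of Hensley and Simmons, and confirms a conjecture of Kleinbock and Mirzadeh for these sets.

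## 1. Introduction

When a hole is cut in the phase space of a chaotic map, two numbers describe the loss. The *escape rate* measures how quickly mass disappears, and the *dimension of the surviving set* measures what is left. Keller and Liverani [KL09] found the first-order behaviour of the escape rate for small holes by perturbing a transfer operator with a spectral gap. Atnip, Froyland, González-Tokman and Vaienti [AFGV22] extended that formula to operator cocycles and random holes. The quenched theory developed since then is also spectral [AFGV23, AFGNV26].

The corresponding question for dimension is older. Hensley [Hen92] showed that the continued fractions with digits at most $N$ form a set of dimension $1-6/(\pi^2N)+o(1/N)$. Ferguson and Pollicott [FP12] proved a formula of this kind for conformal repellers, and Simmons [Sim18] proved one for badly approximable matrices with equal weights. In all three cases the expansion is conformal, so the loss of dimension is governed by the escape rate and a single Lyapunov exponent.

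Without conformality the escape rate no longer determines the dimension, because one must also know in which directions the mass is lost. Hunt, Ott and Yorke [HOY96] conjectured a dimension formula for typical chaotic saddles, which for slow escape places the whole loss in the fastest direction. The only non-conformal first-order formula known to us is that of Ferguson, Jordan and Rams [FJR15] for Bedford–McMullen carpets. For homogeneous flows, Kleinbock and Mirzadeh [KMi20] bounded the codimension from below by the measure of the hole divided by a logarithm. They conjectured that it is asymptotically proportional to the measure of the hole.

### 1.1. Quenched escape rates without a spectral gap

Let $f$ be a $C^2$ partially hyperbolic diffeomorphism of a closed $d$-manifold $M$. We assume that $f$ preserves a smooth probability $\mu$ and that its unstable leaves equidistribute exponentially fast. Examples include all volume-preserving Anosov diffeomorphisms and time-one maps of geodesic flows in negative curvature.

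Let $(\Omega,m,\sigma)$ be an invertible ergodic system, and let $H_{\omega,\epsilon}\subset B(z_\omega,\epsilon)$ be random holes. For $n\le\infty$ put
$$X_{\omega,n,\epsilon}=\{x\in M: f^jx\notin H_{\sigma^j\omega,\epsilon}\text{ for }0\le j<n\}.$$
The constant $\Theta$ is defined in Section 3. If $\mu(H_{\omega,\epsilon})\sim t_\omega\epsilon^d$ and the local extremal indices $\theta_{\omega,0}$ of [AFGV22] exist, then $\Theta=\int t_\omega\theta_{\omega,0}\,dm$.

> **Theorem A:** Assume (D1), (D2), (H1) and (H2) (see Section 3). For $m$-a.e. $\omega$, the upper and lower limits of $-\frac1n\log\mu(X_{\omega,n,\epsilon})$ as $n\to\infty$ both equal
> $$\Theta\epsilon^d+o(\epsilon^d).$$

Here and in Theorem B, the bound on the error does not depend on $\omega$.

### 1.2. The dimension of a non-conformal surviving set

Let $\lambda$ be the largest Lyapunov exponent of $\mu$. The following is our main result.

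> **Theorem B:** Assume (D1) and (D2). There is a set $Z\subset M$ with $\mu(Z)=1$ and the following property. If the holes satisfy (H1) and (H2), and $z_\omega\in Z$ almost surely, then for $m$-a.e. $\omega$ the Hausdorff and upper box dimensions of $X_{\omega,\infty,\epsilon}$ both equal
> $$d-\frac{\Theta}{\lambda}\,\epsilon^d+o(\epsilon^d).$$

> **Corollary B:** Under (D1) and (D2), for $\mu$-a.e. $z$,
> $$\lim_{\epsilon\to0}\frac{d-\dim_H\{x:f^jx\notin B(z,\epsilon)\text{ for all }j\ge0\}}{\mu(B(z,\epsilon))}=\frac1\lambda .$$

Thus the value predicted in [HOY96] is correct to first order for every map in this class. For algebraic systems $Z=M$, which proves the conjecture of [KMi20] for shrinking balls and discrete time on compact homogeneous spaces (see Section 7).

### 1.3. Badly approximable matrices with weights

Let $a_1\ge\dots\ge a_{d_1}>0$ and $b_1\ge\dots\ge b_{d_2}>0$ satisfy $\sum a_i=\sum b_i=1$. Write $\|x\|_a=\max|x_i|^{1/a_i}$ and $\|y\|_b=\max|y_i|^{1/b_i}$. Let $\mathrm{Bad}(\tau)$ be the set of real $d_1\times d_2$ matrices $A$ such that
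$$\|A\mathbf q+\mathbf p\|_a\,\|\mathbf q\|_b\ge\tau\qquad\text{for all }\mathbf p\in\mathbb Z^{d_1},\ \mathbf q\in\mathbb Z^{d_2}\setminus\{0\}.$$

> **Theorem C:** Let $d=d_1+d_2\ge3$. As $\tau\to0$,
> $$\dim_H\mathrm{Bad}(\tau)=d_1d_2-\frac{2^{d-1}}{\zeta(d)\,(a_1+b_1)}\,\tau+o(\tau).$$

The case of equal weights, which includes $d=2$, is in [Hen92, Sim18]. For general weights, [KMi20] gives a lower bound of order $\tau/\log(1/\tau)$ on the codimension.

### 1.4. Method and scope

The main difficulty is the lower bound on dimension. We cut time into windows of length about $\epsilon^{-d}$. An event whose probability per window tends to zero, however slowly, can then be forbidden in every window at a cost of $o(\epsilon^d)$ in the escape rate.

We forbid two such events. The first is that a tangent vector stops growing at the top rate. The second is that the orbit passes the holes too rarely along the direction of that vector. The remaining set is porous along lines, and its gaps account for the whole escape rate.

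The counting argument adapts the one-sided local lemma of Peres and Schlag [PS10]. The gap estimate is related to mean porosity [KR97, Shm12], and the tilings follow [KM96, Dol04]. Passing growth from one window to the next is in the spirit of the avalanche principle [GS01].

Throughout, the holes are random and the map is fixed. For nonlinear maps we do not know whether $Z=M$.

## 2. Sequential sieve theorem

This section involves no dynamics. Let $G_0\subset\mathbb R^u$ be a bounded Borel set carrying a nonzero finite measure $|\cdot|$. Fix $\chi>0$, $\delta\in(0,1/6)$, $K\ge1$, integers $J\ge3$ and $w\ge1$, and a multiple $L\ge Jw$ of $w$. Put
$$\beta=\frac{\delta}{2J}e^{-J(4K+1)}.$$
The index $n$ runs through multiples of $w$. We consider sets $G_n$ with the following properties.

- **(S1)** $G_n$ is a finite disjoint union of Borel *cells* of diameter at most $e^{-\chi n}$. The set $G_0$ is a single cell, and each cell of $G_n$ lies in a cell of $G_{n-w}$.
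- **(S2)** $G_{n-w}\setminus G_n\subset E_n\cup F_n$, where $F_n=\emptyset$ unless $L\mid n$.
- **(S3)** $|Q\cap E_n|\le p_n|Q|$ for each cell $Q$ of $G_{(n-Jw)^+}$. Here $p_n\le\beta$, and any $L/w$ consecutive $p_n$ sum to at most $K$.
- **(S4)** $|Q\cap F_n|\le\beta|Q|$ for each cell $Q$ of $G_{(n-JL)^+}$.

**Theorem 2.1.** *Assume (S1)–(S4), and let*
$$\rho>(1+8\delta)\limsup_{n\to\infty}\frac1n\sum_{k\le n}p_k+\frac{2\delta}L .$$

1. *We have $|G_n|\ge c_0e^{-\rho n}|G_0|$, where $c_0>0$ depends only on the parameters and the sequence $(p_n)$.*
2. *Let $s>0$. Suppose that $|G_n\cap D|\le e^{-s\chi n}e^{-\rho n}$ for all large multiples $n$ of $L$ and all balls $D$ of radius $e^{-\chi n}$. Then $\dim_H\bigcap_n\overline{G_n}\ge s$.*

*Proof.* Put $x_n=(1+3\delta)p_n+\delta\mathbf 1_{L\mid n}\le2\delta$. Since $-\log(1-x)\le(1+3\delta)x$ on $[0,2\delta]$, we have $\prod_{k\le n}(1-x_k)\ge c_0e^{-\rho n}$.

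Take a countable family of open balls with radii $r_i$. For (1) the family is empty, and for (2) the sum $\sum r_i^s$ is sufficiently small. Let $n_i$ be the least multiple of $L$ with $e^{-\chi n_i}\le r_i$. Obtain $G_n'$ from $G_n$ by deleting, whenever $n_i\le n$, the cells of $G_{n_i}$ that meet the $i$th ball. Then $G'_n$ is a union of cells of $G_n$.

We prove by induction that
$$|G_n'|\ge(1-x_n)|G'_{n-w}|.\tag{2.1}$$
The earlier cases of (2.1) give
$$|G'_{(n-Jw)^+}|\le\frac{|G'_{n-w}|}{1-2J\beta-\delta}\le(1+3\delta)|G'_{n-w}|,\qquad |G'_{(n-JL)^+}|\le e^{J(4K+1)}|G'_{n-w}|.$$
Sum (S3) and (S4) over the cells of these two sets. It follows that $E_n$ occupies a proportion at most $(1+3\delta)p_n$ of $G'_{n-w}$, and $F_n$ a proportion at most $\delta/2$.

If $n_i=n$, the cells deleted for the $i$th ball are covered by at most $C_L$ balls of radius $e^{-\chi n}$. These deletions therefore remove at most $C_Le^{-\rho n}\sum r_i^s$. This is at most $\frac\delta2|G'_{n-w}|$ when $\sum r_i^s$ is below a threshold independent of $n$. So (2.1) holds, and (1) follows.

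Finally, $\bigcap\overline{G_n'}$ is nonempty and misses all the balls. Hence no family with $\sum r_i^s$ small covers $\bigcap\overline{G_n}$, which proves (2). ∎

We will check the hypothesis of (2) one line at a time. For an integer $R\ge3$ define
$$k_R(x)=\frac1{\log R}\int_{R^\delta}^R\Big(1-\frac{|x|}t\Big)^+\frac{dt}{t^2}.$$
This kernel is even, Lipschitz and supported in $[-R,R]$. It satisfies $\int k_R=1-\delta$ and $k_R\le R^{-\delta}$.

**Lemma 2.2.** *Let $A$ be a Borel subset of an interval of length $r$. Let $s_j:\Gamma_j\to(0,r/R]$ be finitely many Borel functions on Borel sets $\Gamma_j\subset\mathbb R$. Assume that*

1. *$[y-s_j(y),y+s_j(y)]\cap A=\emptyset$ for $y\in\Gamma_j$;*
2. *$s_j(y)\ge Rs_{j'}(y)$ whenever $j<j'$ and $y\in\Gamma_j\cap\Gamma_{j'}$.*

*If*
$$\sum_j\int_{\Gamma_j}k_R\Big(\frac{x-y}{s_j(y)}\Big)\frac{dy}{s_j(y)}\ge S\qquad\text{for all }x\in A,\tag{2.2}$$
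*then $\mathrm{Leb}(A)\le3re^{-S}$.*

*Proof.* Choose $\alpha$ uniformly in $[0,1)$ and put $t_i=rR^{-i-\alpha}$ for $i\ge0$. Then choose $\xi$ uniformly in $[0,t_0)$. The grids $\xi+t_i\mathbb Z$ define nested partitions into intervals. Let $I_i(x)$ be the interval of level $i$ containing $x$, and let $\pi_i(x)$ be the proportion of its children that miss $A$.

Give each interval of level $0$ that meets $A$ a mass equal to its length. Repeatedly divide the mass of each interval equally among its children that meet $A$. At level $n$ the density on $A$ is $\prod_{i<n}(1-\pi_i)^{-1}$, so
$$\int_A\exp\Big(\sum_i\pi_i(x)\Big)dx\le3r.\tag{2.3}$$

For $y\in\Gamma_j$, let $i(j,y)$ be the level with $t_i\in(s_j(y),Rs_j(y)]$. By (1), the interval $I_{i(j,y)+1}(y)$ misses $A$. By (2), different $j$ give different levels for the same $y$. Hence
$$\sum_i\pi_i(x)\ge\sum_j\int_{\Gamma_j}\mathbf 1\{y\in I_{i(j,y)}(x)\}\frac{dy}{t_{i(j,y)}}.$$

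The variable $\log(t_{i(j,y)}/s_j(y))$ is uniform on $(0,\log R]$. Given $\alpha$, the points $x$ and $y$ share an interval of level $i$ with probability $(1-|x-y|/t_i)^+$. So the expectation of the right-hand side is at least the sum in (2.2). Now take expectations in (2.3) and apply Jensen's inequality. ∎

## 3. Random open systems

We make the following assumptions on the closed system.

- **(D1)** $f$ is a $C^2$ diffeomorphism of a closed connected Riemannian $d$-manifold $M$, preserving a probability $\mu$ with smooth positive density. There is a dominated splitting $TM=E^u\oplus E^{cs}$, with $u=\dim E^u\ge1$ and $|Df\,e|\ge e^\chi|e|$ on $E^u$ for some $\chi>0$.
- **(D2)** There are $C,c>0$ with the following property. If $a$ is a Lipschitz function on an unstable leaf, supported in a leaf ball of radius $1$, and $g$ is Lipschitz on $M$, then
$$\Big|\int a\cdot g\circ f^n\,d\mathrm{vol}-\mu(g)\int a\,d\mathrm{vol}\Big|\le Ce^{-cn}\|a\|_{\rm Lip}\|g\|_{\rm Lip}.$$

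In particular, $\mu$ is ergodic. For the holes, put
$$H^{(q)}_{\omega,\epsilon}=H_{\omega,\epsilon}\setminus\bigcup_{i=1}^qf^i(H_{\sigma^{-i}\omega,\epsilon}).$$
These are the points of the hole that were in no hole during the previous $q$ steps.

- **(H1)** The holes are open and jointly measurable in $(\omega,x)$, and $H_{\omega,\epsilon}\subset B(z_\omega,\epsilon)$ with $z_\omega$ measurable. There is $C_0\ge1$ such that, for $t\in(0,1]$, the $t\epsilon$-neighbourhood of $\partial H_{\omega,\epsilon}$ has measure at most $C_0t\epsilon^d$.
- **(H2)** For each $q$, the limit $\Theta_q=\lim_{\epsilon\to0}\epsilon^{-d}\int\mu(H^{(q)}_{\omega,\epsilon})\,dm$ exists.

The sequence $\Theta_q$ decreases, and we set $\Theta=\lim_q\Theta_q$. Condition (H2) is an averaged form of condition (C8) of [AFGV22], since $\mu(H^{(k)}_{\omega,\epsilon})-\mu(H^{(k+1)}_{\omega,\epsilon})=\hat q^{(k)}_{\omega,\epsilon}\,\mu(H_{\omega,\epsilon})$ in the notation of that paper. For balls it holds automatically (Example 2).

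### 3.1. Tiles

Embed $M$ isometrically in a Euclidean space. We use the following standard consequences of (D1); see [Pes04].

- The bundle $E^u$ is Hölder, and its leaves are $C^2$ with uniformly bounded curvature.
- The logarithm of the Jacobian of $f^{-n}$ along leaves is Lipschitz on leaves, uniformly in $n\ge0$.
- The conditional measures of $\mu$ on the plaques of a foliation box have densities bounded above and below.

Fix $r_0\in(0,1)$ so small that leaf balls of radius $10r_0$ are nearly flat graphs. Each leaf has a partition into sets of diameter at most $r_0$ and volume at least $C^{-1}$, whose boundaries have $t$-neighbourhoods of volume at most $Ct$. To construct it, take a maximal $r_0/4$-separated set and give each of its points a disc of radius $r_0/10$. Then distribute the remainder, in order, among the concentric discs of radius $r_0/3$. We use foliation boxes whose plaques have the same three properties.

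Fix a plaque $W_0$ in a leaf $W$, and write $|\cdot|$ for volume on $W$. For $n\ge1$, an *$n$-tile* is the preimage under $f^n$ of an element of the partition of $f^nW$. The only $0$-tile is $W_0$. Every $n$-tile $Q$ has the following properties.

- **(T1)** $\operatorname{diam}f^jQ\le e^{-\chi(n-j)}$ for $j\le n$.
- **(T2)** For $t\le1$, the points $x$ with $f^nx$ within leaf distance $t$ of $\partial f^nQ$ have volume at most $Ct|Q|$.
- **(T3)** The mean of $g\circ f^{n+k}$ over $Q$ differs from $\mu(g)$ by at most $Ce^{-ck}\|g\|_{\rm Lip}$.

Property (T2) follows from bounded distortion. Property (T3), with a smaller $c$, follows from (D2) after cutting off the pushed-forward density near $\partial f^nQ$.

### 3.2. Parameters and short returns

Constants $C,c$ depend only on $f$ and $C_0$. The other parameters are chosen in the following order.

1. Fix $\delta\in(0,1/6)$ and put $\eta=\delta/(4C_0)$.
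2. Fix a rational $\gamma>0$ smaller than $\delta$, than $\chi/8$, and than the gap between $\lambda$ and the next distinct Lyapunov exponent.
3. Fix $N$ so that $\varphi=N^{-1}\log\|Df^N\|$ has mean $\bar\varphi\in[\lambda,\lambda+\gamma/2)$.
4. Fix $K$ and $J=2J'\ge4$, large in terms of $f$. These determine $\beta$.
5. Fix $R$ large. Then fix $q$ so large that $e^{\chi q}\ge R$, that $e^{-\chi q}$ is small compared with $\delta$, and that $\Theta_q\le\Theta+\delta$.
6. Let $\epsilon$ be small, and put
$$\tau=\epsilon^d,\qquad \ell=\lceil\log^2\tau\rceil,\qquad w=\ell^2,\qquad L=w\lceil1/(\tau w)\rceil.\tag{3.1}$$

Thus $\tau L\to1$. The symbols $O$ and $o$ refer to $\epsilon\to0$. They may depend on the earlier parameters, but they are uniform in $\omega$, in time and in the tile. A quantity is *negligible* if it is $O(\tau^k)$ for every $k$, as $e^{-c\ell}$ is.

The function $\varphi$ is positive and Lipschitz. Write $S_n\varphi$ for its Birkhoff sums. Cutting an orbit into blocks of length $N$ in the $N$ possible ways and averaging gives
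$$\|Df^n(p)\|\le C_Ne^{S_n\varphi(p)}.\tag{3.2}$$

Fix $\omega$, and write
$$z_j=z_{\sigma^j\omega},\quad H_j=H_{\sigma^j\omega,\epsilon},\quad H_j^*=H^{(q)}_{\sigma^j\omega,\epsilon},\quad\kappa_j=\mu(H_j^*)\le C\tau.$$
By Birkhoff's theorem, for a.e. $\omega$ the averages of the $\kappa_j$ converge to a constant $\bar\kappa$ with $|\bar\kappa-\Theta\tau|\le2\delta\tau$. Since $\delta$ is arbitrary, it suffices to prove Theorems A and B with $\bar\kappa$ in place of $\Theta\tau$ and with errors at most $C\delta\tau$.

By (H1), the $t\epsilon$-neighbourhood of $\partial H_j^*$ has measure $O(t\tau)$. So there are functions $h_j:M\to[0,1]$ with Lipschitz constant $O(1/\epsilon)$ such that
$$\mu(h_j)\ge\kappa_j-\delta\tau,\qquad\{h_j>0\}\subset\{p\in H_j^*:B(p,2\eta\epsilon)\subset H_j\}.\tag{3.3}$$
We extend $h_j$ to the ambient space, with values in $[0,1]$, Lipschitz constant $O(1/\epsilon)$, and support within $2\epsilon$ of $z_j$.

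**Lemma 3.1.** *Let $B,B'\subset M$ be balls of radius $r\in[\epsilon,\sqrt\epsilon]$. If $Q$ is an $n$-tile, $j\ge n+\ell$ and $k\ge1$, then*
$$|Q\cap f^{-j}B\cap f^{-j-k}B'|\le Cr^d(e^{-\chi k}+r)|Q|.$$

*Proof.* The set $B'\cap f^{j+k}W$ is covered by leaf balls of radius $3r$ with $2r_0$-separated centres. Keep those that meet $f^{j+k}(Q\cap f^{-j}B)$.

The concentric balls of radius $t=\min(re^{\chi k},r_0)$ are disjoint. Their preimages under $f^k$ lie within leaf distance $4r$ of $f^jQ\cap B$. By (T2) and (T3), their preimages in $W$ have total volume at most $Cr^d|Q|$. By bounded distortion, the balls of radius $3r$ contribute at most $Cr/t$ times this volume. ∎

## 4. Quenched escape rate asymptotics

Let $X_n^-=\{x:h_j(f^jx)=0\text{ for }0\le j<n\}$. This set contains $X_{\omega,n,\epsilon}$.

**Lemma 4.1.** *If $w\mid n$, then $\mu(X_n^-)\le C\exp\big(-\sum_{j<n}\kappa_j+3\delta\tau n\big)$.*

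*Proof.* Let $U_n$ be the union of the $n$-tiles that meet $W_0\cap X_n^-$. Let $P$ be the product of the functions $1-h_j\circ f^j$ over $n+\ell\le j<n+w-\ell$. By (T1), $1-P$ is negligible on $U_{n+w}$. Also
$$P\le1-\sum_jh_j\circ f^j+\sum_{j<j'}(h_j\circ f^j)(h_{j'}\circ f^{j'}).$$

Terms with $j'-j\le q$ vanish by (3.3). By Lemma 3.1, the other pairs have total mean at most $Cw\tau(e^{-\chi q}+w\epsilon)$ on any $n$-tile. Each tile of $U_{n+w}$ meets a tile of $U_n$. So (T2), (T3) and $\ell=o(w)$ give
$$|U_{n+w}|\le\Big(1-\sum_{j=n}^{n+w-1}\kappa_j+3\delta\tau w\Big)|U_n|.$$
Iterate this, and integrate over the plaques of finitely many foliation boxes. ∎

*Proof of Theorem A.* Lemma 4.1 bounds the escape rate from below. For the other bound, put $G_0=W_0$ and use the orthogonal projection to a tangent plane as a chart.

Let $G_n$ be the union of the $n$-tiles that lie in a single cell of $G_{n-w}$ and miss $f^{-j}H_j^*$ for all $j\ge0$ in $[n-2w,n-w)$. For $j<\ell$ we use $H_j$ in place of $H_j^*$. A first visit to a hole at a time $j\ge\ell$ is a visit to $H_j^*$, so
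$$G_n\subset X_{\omega,n-w,\epsilon}.\tag{4.1}$$

Let $E_n=G_{n-w}\setminus G_n$ and $F_n=\emptyset$. By (T2), the tiles that cross the boundary of a cell occupy a negligible part of it. By (T1), a tile rejected because of $H_j^*$ is mapped by $f^j$ into the $\epsilon^2$-neighbourhood of $H_j^*$. Applying (T3) to a Lipschitz majorant gives (S3) with
$$p_n=\sum_{n-2w\le j<n-w}\kappa_j+o(\tau w),\tag{4.2}$$
apart from the contribution of the times $j<\ell$.

The set $\bigcup_{j<\ell}f^{-j}B(z_j,2\epsilon)$ has measure $o(1)$. For at least half of the plaques in a fixed box, these times therefore add only $o(1)$ to $p_{2w}$. On those plaques Theorem 2.1(1) applies with $\rho=\bar\kappa+C\delta\tau$. Integrating over them gives $\mu(X_{\omega,n,\epsilon})\ge\mathrm{const}\cdot e^{-\rho n}$. ∎

## 5. Dimension of the surviving set

### 5.1. The upper bound

We first show that there is $c_\gamma>0$, independent of $\epsilon$, with
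$$\mu\big(S_n\varphi>(\lambda+\gamma)n\big)\le C_\gamma e^{-c_\gamma n}.\tag{5.1}$$
Let $k$ be large and $t=k^{-2}$. Put $I_n=\sum|Q|\sup_Qe^{tS_n\varphi}$, summed over the $n$-tiles that meet $W_0$.

By (T3), the mean of $S_k\varphi\circ f^n$ on such a tile is at most $k\bar\varphi+C_N$. The sum $S_n\varphi$ has bounded oscillation on each $n$-tile and its neighbours. Using $e^y\le1+y+y^2$ for $|y|\le1$, together with (T2), we get
$$I_{n+k}\le I_n\exp\big(t(k\bar\varphi+C_N')\big).$$
Take $k>4C_N'/\gamma$. Markov's inequality then gives (5.1).

Now put $r=C_N^{-1}\eta\epsilon\, e^{-(\lambda+2\gamma)n}$. Suppose that $y$ is within $r$ of a point $x\in X_{\omega,\infty,\epsilon}$, and that $S_n\varphi(y)\le(\lambda+\gamma)n$. The function $\varphi$ varies by less than $\gamma$ on sets of diameter $\eta\epsilon$. So, by (3.2) and induction, the first $n$ images of a shortest path from $x$ to $y$ have length at most $\eta\epsilon$. By (3.3), $y\in X_n^-$.

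The $r$-neighbourhood of $X_{\omega,\infty,\epsilon}$ therefore has measure at most $\mu(X_n^-)+C_\gamma e^{-c_\gamma n}$. For small $\epsilon$, Lemma 4.1 yields
$$\overline{\dim}_BX_{\omega,\infty,\epsilon}\le d-\frac{\bar\kappa-3\delta\tau}{\lambda+2\gamma}\le d-\frac{\bar\kappa}\lambda+C\delta\tau.\tag{5.2}$$

### 5.2. Vectors that grow at the top rate

For $0\ne e\in T_pM$ and integers $i\le j$, put
$$\Delta(e;i,j)=\sum_{k=i}^{j-1}\varphi(f^kp)-\log\frac{|Df^je|}{|Df^ie|}.$$
This measures how far the growth of $e$ falls short of the bound (3.2). It is additive over time intervals and is at least $-\log C_N$.

Let $Y_L$ be the set of $p$ for which at least one of the following holds:

- (a) $S_L\varphi(p)<(\lambda-\gamma)L$;
- (b) $\Delta(e;0,L)>3\gamma L/4$ for all nonzero $e\in E^u_p$;
- (c) some $e\in T_pM$ satisfies $\Delta(e;0,L)\le\gamma L<\Delta(e;L,2L)$.

Let $Y_L'$ be the set of $p$ for which there are $e\in T_pM$, $L\le n<2L$ and $0\le k\le n$ with
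$$\Delta(e;-n,-n+L)\le\gamma L\qquad\text{and}\qquad\Delta(e;-k,0)>\frac{\chi k}4+\frac{\log L}{4d}.$$
Write $\widetilde Y_L$ and $\widetilde Y_L'$ for the $e^{-C_1L}$-neighbourhoods of these two sets.

**Lemma 5.1.** *If $C_1$ is large in terms of $f$, then $\mu$-a.e. point lies outside $\widetilde Y_L\cup\widetilde Y'_L$ for all large integers $L$.*

*Proof.* The quantities above are Birkhoff sums of Lipschitz functions for the projectivised derivative, over times in $[-2L,2L]$. That map is bi-Lipschitz, and $E^u$ is Hölder. So a point of $\widetilde Y_L$ or $\widetilde Y'_L$ satisfies the defining inequalities with each one relaxed by $1$.

Let $p$ be regular for the two-sided theorems of Oseledets and Birkhoff. Write $e=\sum e_i$ in the Oseledets splitting, with exponents $\lambda_i$. Angles between the Oseledets spaces are subexponential along the orbit. Hence, uniformly in $e$,
$$\log|Df^ke|=\Psi_e(k)+o(|k|)\quad\text{as }|k|\to\infty,\qquad\Psi_e(k)=\max_i(\lambda_ik+\log|e_i|).$$
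The function $\Psi_e$ is convex, and its slopes are Lyapunov exponents.

The relaxed form of (a) fails for large $L$, since $\bar\varphi\ge\lambda$. So does (b), since the top Oseledets space lies in $E^u$ and $\bar\varphi<\lambda+\gamma/2$.

In (c), the mean slope of $\Psi_e$ on $[0,L]$ is at least $\lambda-\gamma-o(1)$, which exceeds every exponent other than $\lambda$. By convexity the slope equals $\lambda$ on $[L,\infty)$. Thus $\Delta(e;L,2L)\le\gamma L/2+o(L)$, and (c) fails.

For $Y'_L$, convexity shows that the mean slope on $[-k,0]$ is at least the mean slope on $[-n,-n+L]$. The latter is at least $\bar\varphi-2\gamma$ for large $L$. Since $2\gamma<\chi/4$, we obtain $\Delta(e;-k,0)\le\chi k/4+C(p)$. ∎

For each $L_0$, consider the set of points that lie outside $\widetilde Y_L'$ for all $L\ge L_0$. We define $Z$ to be the set of $z$ which, for each of the countably many admissible pairs $(\gamma,N)$, are Lebesgue density points of one of these sets. Then $\mu(Z)=1$.

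Assume from now on that $z_\omega\in Z$ almost surely, and put $B_j=B(z_j,4R\epsilon)$. The bounded random variable $\tau^{-1}\mu(\widetilde Y_L'\cap B(z_\omega,8R\epsilon))$ tends to zero with $\epsilon$. Call a time $j$ *usable* if the value of this variable at $\sigma^j\omega$ is at most the square root of its mean. Then usable times have density $1-o(1)$, and
$$\mu(\widetilde Y_L'\cap2B_j)=o(\tau)\qquad\text{for usable }j.\tag{5.3}$$

Let $\mathcal U_i$ be the set of usable times in the window $[iL,(i+1)L)$, and put
$$T_i=Y_L\cup\bigcup_{j\in\mathcal U_i}f^{-(j-iL)}(Y_L'\cap B_j).$$
By Lemma 5.1 and (5.3), there is $C_2$ such that the $e^{-C_2L}$-neighbourhood $\widetilde T_i$ of $T_i$ satisfies
$$\mu(\widetilde T_i)=o(1)\qquad\text{uniformly in }i.\tag{5.4}$$

Let $v$ be one of the $u$ coordinate vector fields of the chart, defined on a leaf neighbourhood of $W_0$. Put $V_j(x)=Df^j(x)v(x)$.

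Divide $W\cap f^{-j}B_j$ into *$j$-pieces*: two points belong to the same piece if their images under $f^j$ are at leaf distance at most $r_0$. By bounded curvature, that distance is then at most $9R\epsilon$. We consider only $j\ge L$ and pieces that meet $W_0$. A piece is *straight* for $v$ if
$$|V_j(y)-V_j(y')|\le\epsilon^{2/3}|V_j(y)|\qquad\text{for all }y,y'\text{ in it}.$$

**Lemma 5.2.** *Let $x\in W_0$ satisfy $f^{iL}x\notin T_i$ for $0\le i\le i_0$. Then there is a coordinate field $v$ with $\Delta(v(x);0,L)\le\gamma L$. For any such $v$, any $1\le i\le i_0$ and any $j\in\mathcal U_i$:*

1. *$|V_j(x)|\ge e^{(\lambda-2\gamma)iL}|v(x)|$;*
2. *if $f^jx\in B_j$, then the $j$-piece containing $x$ is straight for $v$.*

*Proof.* Since (b) fails at $x$, some vector in $E^u_x$ has $\Delta\le3\gamma L/4$ on $[0,L]$. Expanding it in the coordinate frame gives $v$. Abbreviate $\Delta(k,j)=\Delta(v(x);k,j)$.

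The failure of (c) gives, by induction, $\Delta(iL,(i+1)L)\le\gamma L$ for all $i\le i_0$. Together with the failure of (a) and the expansion on $E^u$, this proves (1).

For (2) we have $f^jx\notin Y_L'$. Taking $n=j-(i-1)L$ in the definition of $Y'_L$ bounds $\Delta(k,j)$ for $k\ge(i-1)L$. For smaller $k$, the bounds on whole windows give $\Delta(k,(i-1)L)\le\gamma(j-k)+\log C_N$. Hence
$$\Delta(k,j)\le\frac\chi2(j-k)+\frac{\log L}{4d}+\log C_N\qquad(0\le k\le j).\tag{5.5}$$

Let $\mathbf A_p$ be $Df(p)$ composed with the orthogonal projection onto $T_pM$. It is Lipschitz in $p$. For $y$ in the piece of $x$, write $x_k=f^kx$ and $y_k=f^ky$. Then
$$V_j(y)-V_j(x)=\mathbf A_{y_{j-1}}\cdots\mathbf A_{y_0}\big(v(y)-v(x)\big)+\sum_{k<j}\mathbf A_{y_{j-1}}\cdots\mathbf A_{y_{k+1}}(\mathbf A_{y_k}-\mathbf A_{x_k})V_k(x).$$

We have $|y_k-x_k|=O(\epsilon e^{-\chi(j-k)})$, so the sums of $\varphi$ along the two orbits differ by $O(1)$. Bounding the products by (3.2) and using (5.5),
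$$\frac{|V_j(y)-V_j(x)|}{|V_j(x)|}\le O(\epsilon)\sum_{k\le j}e^{\Delta(k,j)-\chi(j-k)}=O(\epsilon L^{1/(4d)})=O(\epsilon^{3/4}).\qquad∎$$

### 5.3. A law of large numbers for gaps

Fix $v$. In each $j$-piece $P$ choose a point, and let $e_P$ be the unit vector along $V_j$ at that point. For $x\in P$ put
$$\psi_j(x)=\Big(\int k_R(t)\,h_j(f^jx+t\eta\epsilon\, e_P)\,dt-\sqrt\epsilon\Big)^+,$$
and put $\psi_j=0$ outside the pieces. This function records how much of the hole is seen from $f^jx$ in the direction $e_P$. It is defined whether or not $P$ is straight.

The function $\psi_j$ vanishes unless $f^jx$ is within $2R\epsilon$ of $z_j$. So $\psi_j\circ f^{-j}$ is $O(1/\epsilon)$-Lipschitz on the leaf $f^jW$. Also $\psi_j\le\min(1,4R^{-\delta}/\eta)$.

**Lemma 5.3.** *There is $C_3$, depending only on $f$, such that the following holds when $R$ is large and $\epsilon$ is small. If $i\ge1$ and $Q\subset W_0$ is an $n$-tile with $n\le(i-1)L$, then*
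$$\sum_{j\in\mathcal U_i}\psi_j\ge\sum_{j\in\mathcal U_i}\kappa_j-C_3\delta$$
*outside a subset of $Q$ of volume at most $\beta|Q|/(2u)$.*

*Proof.* Write $\mathbb E$ for the mean over $Q$.

*Step 1: The mean.* Project $f^jP$ orthogonally to its tangent plane at the chosen point. This moves points by $O(\epsilon^2)$, so it changes $h_j$ by $O(\epsilon)$. The transported volume has constant density up to a factor $1+O(\epsilon)$.

The vector $e_P$ is parallel to the plane. The supports of both integrands on the plane lie inside the projection of $f^jP$. Translation invariance of Lebesgue measure therefore gives
$$\int_P\psi_j=(1-\delta)\int_Ph_j\circ f^j+O(\sqrt\epsilon)|P|.$$

For $j\ge n+\ell$, the pieces occupy a proportion $O(\tau)$ of $Q$, and those crossing $\partial Q$ are negligible. So (T3) gives
$$\mathbb E\psi_j=(1-\delta)\mu(h_j)+o(\tau)\ge\kappa_j-C\delta\tau.\tag{5.6}$$

*Step 2: The variance.* Suppose that $j'\ge j+2\ell$. Up to a negligible part, $Q$ is a union of $(j+\ell)$-tiles, and $\psi_j$ is constant on each of them up to a negligible error. Applying (5.6) to $\psi_{j'}$ on these tiles gives $\operatorname{Cov}(\psi_j,\psi_{j'})=o(\tau^2)$. Such pairs contribute $o(1)$ in total.

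If $0\le j'-j\le(d+1)\chi^{-1}\log R$, we use
$$\mathbb E\psi_j\psi_{j'}\le(\sup\psi_{j'})\,\mathbb E\psi_j\le C\tau R^{-\delta}/\eta.$$
For the remaining pairs, Lemma 3.1 gives
$$\mathbb E\psi_j\psi_{j'}\le CR^d\tau\big(e^{-\chi(j'-j)}+R\epsilon\big).$$

Since $\tau L\le2$, we conclude that
$$\operatorname{Var}\sum_{j\in\mathcal U_i}\psi_j\le C\big(\eta^{-1}R^{-\delta}\log R+R^{-1}\big)+o(1).$$
For large $R$ this is below $\beta\delta^2/(2u)$, and Chebyshev's inequality finishes the proof. ∎

### 5.4. Proof of Theorem B

In view of (5.2), it remains to bound the Hausdorff dimension from below.

*Step 1: A finer sieve.* Repeat the construction in the proof of Theorem A. At time $n=(i+J')L$, also reject every $n$-tile that contains a point $x$ with $f^{iL}x\in T_i$. If $i\ge1$, reject in addition every $n$-tile that contains a point at which the inequality
$$\sum_{j\in\mathcal U_i}\psi_j\ge\sum_{j\in\mathcal U_i}\kappa_j-(C_3+1)\delta\tag{5.7}$$
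fails for one of the $u$ coordinate fields. Let $F_n$ be the union of these extra tiles. The bound (4.2) for the original rejections is unchanged, so only (S4) needs to be checked.

The left side of (5.7) varies by $o(1)$ on an $n$-tile. By Lemma 5.3, the tiles rejected through (5.7) occupy a proportion at most $\beta/2$ of each cell of $G_{(i-J')^+L}$.

Take $J'$ so large that $\min(c,\chi)J'>2C_2$. If $i\ge J'$, then (T1), (T3) and (5.4) show that the tiles rejected through $T_i$ occupy a proportion $o(1)$ of each such cell.

For $i<J'$, those tiles lie in $\bigcup_{i<J'}f^{-iL}\widetilde T_i$, which has $\mu$-measure $o(1)$. Hence (S1)–(S4) hold for at least half of the plaques $W_0$ in a fixed box, and we may again take $\rho=\bar\kappa+C\delta\tau$.

*Step 2: The volume inside a ball.* Let $n$ be a large multiple of $L$, and let $D$ be a ball of radius $r=e^{-\chi n}$ in the chart. Put
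$$n_1=\frac{\chi n}{\lambda-2\gamma}.$$
By Lemma 5.2, $G_n\cap D$ is covered by $u$ sets, one for each coordinate field $v$, on which $\Delta(v(x);0,L)\le\gamma L$. Let $A$ be the intersection of one of these sets with a line in the direction $v$.

We apply Lemma 2.2 to $A$, which lies in an interval of length $2r$. We use the times $j\in\mathcal U_i$ with $n_1\le iL\le n-J'L$. Put $s_j(y)=\eta\epsilon/|V_j(y)|$. Let $\Gamma_j$ consist of the points $y$ of the line that lie in a straight $j$-piece and satisfy $h_j(f^jy)>0$ and $s_j(y)\le2r/R$.

For $y\in\Gamma_j$, straightness and (3.3) show that $f^j$ maps $[y-s_j(y),y+s_j(y)]$ into $H_j$. This interval misses $A$ by (4.1). If $y\in\Gamma_j\cap\Gamma_{j'}$ with $j<j'$, then $j'-j>q$, so $s_j(y)/s_{j'}(y)\ge e^{\chi q}\ge R$. Both hypotheses of Lemma 2.2 therefore hold.

Let $x\in A$ and suppose that $\psi_j(x)>0$. By Lemma 5.2, the piece $P$ containing $x$ is straight, and $s_j\le C\epsilon r\le2r/R$ on $P$. For $y=x+ts_j(x)$ with $|t|\le R$, we have $y\in P$ and
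$$f^jy=f^jx+t\eta\epsilon\, e_P+O(\epsilon^{5/3}),\qquad\frac{s_j(y)}{s_j(x)}=1+O(\epsilon^{2/3}).$$
Since $h_j\le1$ and $k_R$ is Lipschitz,
$$\int_{\Gamma_j}k_R\Big(\frac{x-y}{s_j(y)}\Big)\frac{dy}{s_j(y)}\ge\int k_R(t)\,h_j(f^jx+t\eta\epsilon\, e_P)\,dt-O(\epsilon^{2/3})\ge\psi_j(x).$$

Sum this over $j$. By (5.7), Birkhoff's theorem and the density of usable times, (2.2) holds with $S=\bar\kappa(n-n_1)-C\delta\tau n$ for large $n$. Lemma 2.2 and Fubini's theorem now give
$$|G_n\cap D|\le Ce^{-u\chi n}\exp\big(-\bar\kappa(n-n_1)+C\delta\tau n\big).\tag{5.8}$$

*Step 3: Conclusion.* Since $\gamma<\delta$, (5.8) is the hypothesis of Theorem 2.1(2) with $s=u-\bar\kappa/\lambda-C\delta\tau$. The holes are open, so $\bigcap\overline{G_n}\subset X_{\omega,\infty,\epsilon}$. The surviving set therefore meets a set of closed plaques of positive measure in sets of dimension at least $s$.

The plaques that meet a ball of radius $r$ have transverse measure at most $Cr^{d-u}$. Indeed, each of them, slightly enlarged, has volume at least $r^u/C$ inside the doubled ball. Integrating coverings over plaques, we see that a set of zero $(s'+d-u)$-dimensional Hausdorff measure meets almost every plaque in a set of zero $s'$-dimensional measure. Hence
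$$\dim_HX_{\omega,\infty,\epsilon}\ge s+d-u=d-\bar\kappa/\lambda-C\delta\tau.\qquad∎$$

## 6. Badly approximable matrices

We now prove Theorem C. In this section $d=d_1+d_2$ and $u=d_1d_2$, and we put
$$\lambda=a_1+b_1,\qquad\chi=a_{d_1}+b_{d_2},\qquad\kappa=\frac{2^{d-1}\tau}{\zeta(d)}.$$
The parameters $\ell,w,L$ are defined from $\tau$ by (3.1), and constants $C$ depend only on the weights. By periodicity we may assume $A\in[0,1)^u$.

### 6.1. The open system

Let $\mu$ be the invariant probability on the space of unimodular lattices in $\mathbb R^d$. Put
$$g=\operatorname{diag}(e^{a_1},\dots,e^{a_{d_1}},e^{-b_1},\dots,e^{-b_{d_2}}),\qquad U_A=\begin{pmatrix}I&A\\0&I\end{pmatrix},\qquad\Lambda_A=U_A\mathbb Z^d.$$
Let $D_\tau$ be the map that multiplies each $x_i$ by $\tau^{a_i}$ and fixes $y$. For a symmetric set $\Sigma\subset\mathbb R^d$, let $H(\Sigma)$ be the set of lattices with a primitive vector in $D_\tau\Sigma$. The set
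$$\Sigma_*=\{(x,y):1\le\|y\|_b<e,\ \|x\|_a\|y\|_b<1\}$$
has volume $2^d$.

The map $g$ preserves $\|x\|_a\|y\|_b$ and divides $\|y\|_b$ by $e$. So $A\in\mathrm{Bad}(\tau)$ if and only if $g^j\Lambda_A\notin H(\Sigma_*)$ for all $j\ge0$.

If this condition holds for $j<n$, then $g^n\Lambda_A$ has no nonzero vector shorter than $\tau$. Indeed, a primitive vector with $0<\|y\|_b<1$ passed through the range $1\le\|y\|_b<e$ at an earlier time, so $\|x\|_a\ge\tau$. A nonzero vector with $y=0$ or $\|y\|_b\ge1$ has length at least $1$.

Choose bounded symmetric sets
$$\Sigma_0\Subset\Sigma_1\Subset\Sigma_*\setminus\{y_1=0\},\qquad\Sigma_*\Subset\Sigma_2,$$
with volumes within $\delta$ of $2^d$ and with $\sup_{\Sigma_2}\|y\|_b<e\inf_{\Sigma_1}\|y\|_b$. Here $\Subset$ means that the closure of the first set lies in the interior of the second.

The $t$-neighbourhood of a set of lattices means its image under all matrices within $t$ of the identity. If $\Sigma\Subset\Sigma'$, then the $\tau^2$-neighbourhood of $H(\Sigma)$ lies in $H(\Sigma')$ for small $\tau$.

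An *$n$-box* is a dyadic box in $[0,1)^u$ whose $(i,k)$ side is the power of $2$ in $(\frac12e^{-(a_i+b_k)n},e^{-(a_i+b_k)n}]$. These boxes are nested and have diameter at most $e^{-\chi n}$ in the supremum norm.

We use two published results.

**(L1) Mean values** [Sie45, Rog55]. Let $\Phi,\Phi'\ge0$ be Borel functions on $\mathbb R^d$. With sums over primitive vectors,
$$\int\sum_\xi\Phi(\xi)\,d\mu=\frac{\int\Phi}{\zeta(d)},\qquad\int\sum_{\xi'\ne\pm\xi}\Phi(\xi)\Phi'(\xi')\,d\mu=\frac{\int\Phi\int\Phi'}{\zeta(d)^2}.$$
In particular, $\mu(H(\Sigma))=\tau\operatorname{vol}(\Sigma)/(2\zeta(d))+O(\tau^2)$.

**(L2) Equidistribution** [KM12, KMi20]. There is $c>0$ with the following property. Suppose that an $n$-box $Q$ contains a matrix $A_0$ such that $g^n\Lambda_{A_0}$ has no nonzero vector shorter than $e^{-ck}$. Let $Y$ be a Borel set of lattices, with $e^{-ck}$-neighbourhood $\widetilde Y$. Then
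$$|\{A\in Q:g^{n+k}\Lambda_A\in Y\}|\le\big(\mu(\widetilde Y)+Ce^{-ck}\big)|Q|.$$
This is the effective equidistribution property of $\{U_A\}$ proved in [KMi20], applied to mollified indicators. That property holds once $k$ exceeds a fixed multiple of the logarithm of the inverse injectivity radius. Taking complements gives the matching lower bound.

### 6.2. The upper bound

Let $Q$ be an $n$-box that meets $\mathrm{Bad}(\tau)$. For $n+\ell^{3/2}\le j<n+w-\ell$, put
$$O_j=\{A\in Q:g^j\Lambda_A\in H(\Sigma_1)\}.$$
An $(n+w)$-box that meets some $O_j$ misses $\mathrm{Bad}(\tau)$. By (L1) and (L2), $|O_j|\ge(\kappa-C\delta\tau)|Q|$.

We claim that $|O_j\cap O_{j'}|=O(\tau^2)|Q|$ for $j<j'$. If $j'-j\le2\ell$, apply (L2) to $H(\Sigma_1)\cap g^{j-j'}H(\Sigma_1)$. The relevant neighbourhood lies in $H(\Sigma_*)\cap g^{j-j'}H(\Sigma_*)$. The two visits there come from vectors $\xi'\ne\pm\xi$, so (L1) gives the claim.

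If $j'-j>2\ell$, divide $Q$ into $(j'-\ell)$-boxes. Those that meet $O_j$ occupy a proportion $O(\tau)$. Those on which every lattice $g^{j'-\ell}\Lambda_A$ has a nonzero vector shorter than $\tau$ occupy a proportion $O(\tau^d)$. In each box not of this second kind, (L2) shows that $O_{j'}$ has proportion $O(\tau)$. This proves the claim.

By Bonferroni's inequality, the $O_j$ cover a proportion at least $(\kappa-C\delta\tau)w$ of $Q$. So, for $w\mid n$, the $n$-boxes that meet $\mathrm{Bad}(\tau)$ have total volume at most $e^{-(\kappa-C\delta\tau)n}$. Each of them is a union of cubes of side comparable to $e^{-\lambda n}$. Hence
$$\dim_H\mathrm{Bad}(\tau)\le u-\kappa/\lambda+C\delta\tau.$$

### 6.3. The lower bound

*Step 1: Gaps in a window.* Let $v$ be the matrix whose only nonzero entry is $v_{11}=1$, and put $U^t=U_{t\eta\tau^{a_1}v}$. The map $D_\tau^{-1}U^tD_\tau$ adds $t\eta y_1$ to $x_1$. Choose $\eta$ so that it sends $\Sigma_1$ into $\Sigma_*$ for $|t|\le1$. Given $R$, choose $q$ with $e^{\lambda q}\ge R$. Put
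$$H^*=H(\Sigma_1)\setminus\bigcup_{i=1}^qg^iH(\Sigma_*),\qquad\psi(\Lambda)=\int k_R(t)\,\mathbf 1_{H^*}(U^t\Lambda)\,dt,$$
$$Y=\Big\{\Lambda:\sum_{j<L}\psi(g^j\Lambda)<\kappa L-C_3\delta\Big\}.$$
We show that, for suitable constants $C_2,C_3$ and large $R$, the $e^{-C_2L}$-neighbourhood of $Y$ has measure at most $\beta/2$.

Define $\psi'$ in the same way as $\psi$, with $\Sigma_0$ and $\Sigma_2$ in place of $\Sigma_1$ and $\Sigma_*$. If $C_2$ is large, then $\sum_{j<L}\psi'\circ g^j<\kappa L-C_3\delta$ on that neighbourhood. Put
$$\Phi(\xi)=\sum_{j<L}\int k_R(t)\,\mathbf 1_{D_\tau\Sigma_0}(U^tg^j\xi)\,dt,\qquad\widehat\Phi(\Lambda)=\frac12\sum_{\xi\in\Lambda\text{ primitive}}\Phi(\xi).$$

At most one $j$ contributes to $\Phi(\xi)$, and $|y_1|$ is bounded below on $\Sigma_0$. Hence $\Phi\le C_\delta R^{-\delta}$. By (L1),
$$\mu(\widehat\Phi)\ge\kappa L-C\delta,\qquad\operatorname{Var}\widehat\Phi=\frac{\int\Phi^2}{2\zeta(d)}\le C_\delta R^{-\delta}.$$

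We have $\sum_{j<L}\psi'(g^j\Lambda)=\widehat\Phi(\Lambda)$ unless $\Lambda$ has primitive vectors $\xi'\ne\pm\xi$ with
$$U^tg^j\xi\in D_\tau\Sigma_0,\qquad g^{-i}U^tg^j\xi'\in D_\tau\Sigma_2$$
for some $j<L$, $0\le i\le q$ and $|t|\le R$. The case $\xi'=\pm\xi$ with $i\ge1$ cannot occur, by the choice of $\Sigma_2$.

For each $i$ and $j$, these conditions confine $\xi$ and $\xi'$ to sets of volume $O(\tau)$. By (L1), the exceptional lattices have measure $O(L\tau^2)=o(1)$. Chebyshev's inequality now gives the required bound.

*Step 2: The sieve.* Let $G_0=[0,1)^u$ and $G_n=G_{n-w}\setminus(E_n\cup F_n)$, with $n$-boxes as cells. The deleted sets are as follows.

- $E_n$ is the union of the $n$-boxes that contain some $A$ with $g^j\Lambda_A\in H(\Sigma_*)$ for a time $j\ge0$ in $[n-2w,n-w)$.
- For $n=(i+J')L$ with $i\ge J'$, $F_n$ is the union of the $n$-boxes that contain some $A$ with $g^{iL}\Lambda_A\in Y$. The other $F_n$ are empty.

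Every matrix in a box of $E_n$ satisfies $g^j\Lambda_A\in H(\Sigma_2)$ for the corresponding $j$. For $n\le Jw$ this gives $p_n=O(\tau w)$. Indeed, for each $j$ there are $O(e^j)$ possible vectors $\mathbf q\ne0$, and each confines the uniformly distributed point $A\mathbf q\bmod1$ to a set of volume $O(\tau e^{-j})$.

For any $n'$ and any $A\in G_{n'}$, the lattice $g^{n'}\Lambda_A$ has no nonzero vector shorter than $\tau e^{-w}$. Take $J=2J'$ large in terms of $c$ and $C_2$. Then (L2) gives $p_n=(\kappa+C\delta\tau)w$ for $n>Jw$. Together with Step 1, it also gives (S4). So Theorem 2.1 applies with $\rho=\kappa+C\delta\tau$.

*Step 3: Conclusion.* Let $n$ be a large multiple of $L$, and let $D$ be a ball of radius $e^{-\chi n}$. On a line in the direction $v$, put
$$\Gamma_j=\{A:g^j\Lambda_A\in H^*\},\qquad s_j=\eta\tau^{a_1}e^{-\lambda j},\qquad \chi n/\lambda\le j<n-w.$$
We have $g^j\Lambda_{A+ts_jv}=U^tg^j\Lambda_A$. By the choices of $\eta$ and $q$, Lemma 2.2 applies to the intersection of the line with $G_n\cap D$.

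The $j$th integral in (2.2) equals $\psi(g^j\Lambda_A)$. Points of $G_n$ satisfy $g^{iL}\Lambda_A\notin Y$ for $J'\le i\le n/L-J'$. So (5.8) holds with $\bar\kappa=\kappa$ and $n_1=\chi n/\lambda$.

The inequalities that define $\mathrm{Bad}(\tau)$ are closed conditions, so $\bigcap\overline{G_n}\subset\mathrm{Bad}(\tau)$. Theorem 2.1(2) gives
$$\dim_H\mathrm{Bad}(\tau)\ge u-\kappa/\lambda-C\delta\tau.$$
Since $\delta$ is arbitrary, Theorem C follows. ∎

## 7. Examples

### 7.1. Example 1: Hyperbolic and algebraic systems

Conditions (D1) and (D2) hold for the following systems:

- $C^2$ Anosov diffeomorphisms that preserve a smooth volume;
- time-one maps of smooth contact Anosov flows [Liv04], including geodesic flows of closed negatively curved manifolds;
- ergodic automorphisms of tori and nilmanifolds [GS14];
- exponentially mixing $\mathrm{Ad}$-diagonalisable translations of compact homogeneous spaces [KM96].

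In each case (D2) follows from exponential mixing by the usual thickening of a plaque in the centre-stable direction; see [KM96, Dol04].

In the last two cases the derivative is constant in an invariant frame. With a metric adapted to that frame, the estimates in Lemma 5.1 do not depend on the point. So $Y_L'$ is empty for large $L$, and $Z=M$.

### 7.2. Example 2: Random balls

Let $H_{\omega,\epsilon}=B(z_\omega,r_\omega\epsilon)$ with $0<r_\omega\le1$. Let $\varrho$ be the density of $\mu$, and let $\mathbb B_\omega$ be the ball of radius $r_\omega$ in $T_{z_\omega}M$. Rescaling by $1/\epsilon$ and using bounded convergence gives (H2), with
$$\Theta=\int\varrho(z_\omega)\,\mathrm{Leb}\Big(\mathbb B_\omega\setminus\bigcup_{i\ge1:\ f^iz_{\sigma^{-i}\omega}=z_\omega}Df^i\,\mathbb B_{\sigma^{-i}\omega}\Big)\,dm(\omega).$$

For a fixed ball with a non-periodic centre, the union is empty and $\Theta\epsilon^d\sim\mu(B(z,\epsilon))$. This proves Corollary B.

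At the other extreme, take $(\Omega,m,\sigma)=(M,\mu,f)$ and $z_\omega=\omega$, so that the hole travels along a typical orbit. Then every $i\ge1$ contributes to the union. Theorem B gives the dimension of the set of points whose orbits stay at distance at least $\epsilon$ from that orbit at all times, with a nontrivial extremal index and no periodicity.

### 7.3. Example 3: Simultaneous approximation of two numbers

Let $1/2\le a<1$. Consider the pairs $(x,y)$ such that
$$q\max\big\{\operatorname{dist}(qx,\mathbb Z)^{1/a},\ \operatorname{dist}(qy,\mathbb Z)^{1/(1-a)}\big\}\ge\tau\qquad\text{for all integers }q\ge1.$$
By Theorem C, they form a set of Hausdorff dimension
$$2-\frac{4\tau}{\zeta(3)(1+a)}+o(\tau).$$

## References

- [AFGV22] J. Atnip, G. Froyland, C. González-Tokman, S. Vaienti, *Perturbation formulae for quenched random dynamics with applications to open systems and extreme value theory*, arXiv:2206.02471.
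- [AFGV23] J. Atnip, G. Froyland, C. González-Tokman, S. Vaienti, *Thermodynamic formalism and perturbation formulae for quenched random open dynamical systems*, arXiv:2307.00774.
- [AFGNV26] J. Atnip, G. Froyland, C. González-Tokman, Y. Nakano, S. Vaienti, *Conditional limit theorems in dynamical systems*, arXiv:2611.23662.
- [Dol04] D. Dolgopyat, *Limit theorems for partially hyperbolic systems*, Trans. Amer. Math. Soc. 356 (2004).
- [FJR15] A. Ferguson, T. Jordan, M. Rams, *Dimension of self-affine sets with holes*, Ann. Acad. Sci. Fenn. Math. 40 (2015).
- [FP12] A. Ferguson, M. Pollicott, *Escape rates for Gibbs measures*, Ergodic Theory Dynam. Systems 32 (2012).
- [GS01] M. Goldstein, W. Schlag, *Hölder continuity of the integrated density of states for quasi-periodic Schrödinger equations and averages of shifts of subharmonic functions*, Ann. of Math. 154 (2001).
- [GS14] A. Gorodnik, R. Spatzier, *Exponential mixing of nilmanifold automorphisms*, J. Anal. Math. 123 (2014).
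- [Hen92] D. Hensley, *Continued fraction Cantor sets, Hausdorff dimension, and functional analysis*, J. Number Theory 40 (1992).
- [HOY96] B. Hunt, E. Ott, J. Yorke, *Fractal dimensions of chaotic saddles of dynamical systems*, Phys. Rev. E 54 (1996).
- [KL09] G. Keller, C. Liverani, *Rare events, escape rates and quasistationarity: some exact formulae*, J. Stat. Phys. 135 (2009).
- [KM96] D. Kleinbock, G. Margulis, *Bounded orbits of nonquasiunipotent flows on homogeneous spaces*, Amer. Math. Soc. Transl. Ser. 2, 171 (1996).
- [KM12] D. Kleinbock, G. Margulis, *On effective equidistribution of expanding translates of certain orbits in the space of lattices*, in Number Theory, Analysis and Geometry, Springer (2012).
- [KMi20] D. Kleinbock, S. Mirzadeh, *Dimension estimates for the set of points with non-dense orbit in homogeneous spaces*, Math. Z. 295 (2020).
- [KR97] P. Koskela, S. Rohde, *Hausdorff dimension and mean porosity*, Math. Ann. 309 (1997).
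- [Liv04] C. Liverani, *On contact Anosov flows*, Ann. of Math. 159 (2004).
- [Pes04] Ya. Pesin, *Lectures on Partial Hyperbolicity and Stable Ergodicity*, European Mathematical Society (2004).
- [PS10] Y. Peres, W. Schlag, *Two Erdős problems on lacunary sequences: chromatic number and Diophantine approximation*, Bull. Lond. Math. Soc. 42 (2010).
- [Rog55] C. A. Rogers, *Mean values over the space of lattices*, Acta Math. 94 (1955).
- [Shm12] P. Shmerkin, *The dimension of weakly mean porous measures: a probabilistic approach*, Int. Math. Res. Not. (2012).
- [Sie45] C. L. Siegel, *A mean value theorem in geometry of numbers*, Ann. of Math. 46 (1945).
- [Sim18] D. Simmons, *A Hausdorff measure version of the Jarník–Schmidt theorem*, Math. Proc. Cambridge Philos. Soc. 164 (2018).
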